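\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\f}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}

\begin{document}
\title[Embeddings of preduals]{Preduals of properly infinite $W^\ast$-algebras embed only when the algebras do}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $N$ be properly infinite von Neumann algebras, with $M_\ast$ separable. We prove that $M_\ast$ is isomorphic, as a Banach space, to a subspace of $N_\ast$ if, and only if, $M$ is Jordan isomorphic to the range of a faithful normal conditional expectation on a corner of $N$. Neither injectivity, nor semifiniteness, nor complementation is assumed. This classifies the separable preduals of properly infinite algebras up to isomorphism, in algebraic terms.
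\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

In classical measure theory the Vitali-Hahn-Saks Theorem ties weak compactness to uniform absolute continuity. For a von Neumann algebra $M$ the role of the space of measures is played by the predual $M_\ast$, and Akemann \cite{Ak} found control measures for its weakly compact subsets. The behaviour of these subsets depends on the algebra. Sait\^o \cite{Sa} showed that they detect finiteness, and Chetcuti and Hamhalter \cite{CH} proved that the Vitali-Hahn-Saks Theorem itself is valid exactly for finite algebras. Behind such results lies a general question: how much of $M$ is determined by the linear topological structure of its space of measures?

Isometries of preduals are well understood, since they are governed by Jordan homomorphisms and conditional expectations (see e.g.\ \cite{Ki}). Much less is known about isomorphisms. Haagerup, Rosenthal and Sukochev \cite{HRS} used uniform integrability to show that the predual of an infinite algebra does not embed into that of a finite one. They classified the hyperfinite semifinite preduals and asked whether a type III predual can embed into a semifinite one. Huang and Sukochev \cite{HS} have recently shown that it cannot; see also \cite{GHZ} for hyperfinite algebras of type III. The closest result to ours is due to Haagerup and Musat \cite[Section 2]{HM}. For properly infinite $M$ and $N$ with separable preduals, they obtain an embedding of $M$ into $N$ with a normal conditional expectation under three hypotheses: $N$ is injective, $M_\ast$ embeds into $N_\ast$ completely isomorphically, and the range is complemented by a completely bounded projection.

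In this paper we show that a mere Banach space embedding of $M_\ast$ into $N_\ast$ suffices, whatever $N$ is. The only change needed in the conclusion is that $M$ cannot be told from its opposite algebra (Theorem~\ref{main}). Thus, for properly infinite algebras with separable preduals, the existence of an isomorphic embedding of preduals implies the existence of an isometric and contractively complemented one. Two such preduals are isomorphic exactly when each algebra is Jordan isomorphic to a subalgebra with expectation in a corner of the other (Theorem~\ref{class}). We do not treat Banach space embeddings of preduals of finite algebras, nor the spaces $L^p(M)$ with $p>1$.

The proof has three steps. First, control measures for the rows and the columns of an array of functionals turn an isomorphic embedding into a completely isomorphic one. Secondly, an extremal argument turns the latter into a completely positive one. Thirdly, a completely positive embedding yields a conditional expectation. Several tools come from earlier work. Arrays with Hilbertian rows and columns were studied in \cite{HRS}, and averaging over isometric columns is a method of Christensen and Sinclair \cite{CS}. Lemma~\ref{compact} is a noncommutative form of the Koml\'os type lemma of Delbaen and Schachermayer \cite[Lemma A1.1]{DS}. The idea of detecting expectations by tensors $\sum m_j\otimes\overline{m_j}$ and self-polar forms is due to Pisier and Haagerup (see \cite{Pi,BMO}). Lemma~\ref{lift} is related to the weighted Khintchine inequalities of \cite{Ju,HM2}, and the removal of weights by matrices is in the spirit of \cite{RV}.

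We now fix the notation, referring to \cite{Ta} for operator algebras and to \cite{PX} for the Haagerup spaces $L^p(M)$. We identify $M_\ast$ with $L^1(M)$ through the pairing $\tr(ax)$. Each element of $L^1(M)$ has the form $\xi\eta^\ast$ with $\xi,\eta\in L^2(M)$. An \emph{expected subalgebra} of $N$ is a von Neumann subalgebra $P$ of a corner $eNe$, with unit $e$, that is the range of a faithful normal conditional expectation on $eNe$.

A finite or countably infinite matrix over $L^p(M)$ carries the norm of $L^p(M\ot B(\ell^2))$. Linear maps act on matrices entrywise. We call $T:L^1(M)\to L^1(N)$ a \emph{complete embedding} if there are constants $c,C>0$ such that
\[
c\|x\|\le\|Tx\|\le C\|x\|\quad\text{for all matrices $x$ over }L^1(M).
\]
The adjoint $\f:N\to M$ is then normal and $\|\f\|_{cb}\le C$. By the Hahn-Banach Theorem each contraction in $M_d(M)$ is the image under $\f$ of a matrix of norm at most $1/c$.

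The norm of a matrix $y$ is determined by $yy^\ast$, and also by $y^\ast y$. For a row of matrices over $L^1(N)$ we have
\begin{equation}\label{row}
\|(y_1,\dots,y_n)\|^2\ge\|y_1\|^2+\dots+\|y_n\|^2 .
\end{equation}
To see this, pair the row with the column $(\theta_ju_j)$, where $u_j$ is a contraction norming $y_j$ and $\sum\theta_j^2=1$. The same inequality holds for columns.

If $N$ is properly infinite, we fix isometries $s_j\in N$ with orthogonal ranges. We regard a row $(y_j)$ over $L^p(N)$ as the element $\sum y_js_j^\ast$ of $L^p(N)$, and a column as $\sum s_jy_j$. Doing so in every entry of a matrix does not change its norm.

We shall use the following known results.
\begin{enumerate}
\item[(A)] \cite{Ak} A bounded set $K\subset N_\ast$ is weakly relatively compact if, and only if, $\sup_{y\in K}|\tr(a_ny)|\to0$ for every bounded $\si$-strong$^\ast$ null sequence $(a_n)$ in $N$.
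\item[(B)] \cite{Ha} For every bounded operator $u:\ell^2\to N_\ast$ there are a normal state $\alpha$ and an absolute constant $C$ with
$|\tr(a\,u\xi)|\le C\|u\|\|\xi\|\,\alpha(a^\ast a+aa^\ast)^{1/2}$ for all $a\in N$ and $\xi\in\ell^2$.
\item[(C)] \cite{Ra,RX} Every bounded sequence in $N_\ast$ has a subsequence $(\alpha_k)$ for which there are pairwise orthogonal projections $p_k$ such that $\{\alpha_k-p_k\alpha_kp_k\}$ is weakly relatively compact.
\item[(D)] \cite[Theorem 8.4]{Pa} A complete contraction $\f:N\to B(H)$ has the form $W^\ast\rho(\cdot)V$, where $\rho$ is a $\ast$-representation and $V,W$ are contractions. If $\f$ is normal and $H$ is separable, we may pass to the normal part of $\rho$, and so take for $\rho$ the left action on $L^2(N)\otimes\ell^2$.
\item[(E)] \cite{LP} (The noncommutative Khintchine inequality, in dual form.) There is an absolute constant $K$ with the following property. Let $(x_\iota)$ be a finite family in a von Neumann algebra $A$, with $\sum x_\iota x_\iota^\ast\le1$ and $\sum x_\iota^\ast x_\iota\le1$. Then there is an $A$-valued function $F$ of independent random signs $\ep_\iota$ such that $\|F\|_\infty\le K$ and $\mathbb E(\ep_\iota F)=x_\iota$.
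\item[(F)] \cite[Theorem IX.4.2]{Ta} A unital von Neumann subalgebra that is invariant under the modular group of a faithful normal state is expected.
\end{enumerate}

\section{Results}

\begin{theo}\label{main}
Let $M$ and $N$ be properly infinite von Neumann algebras, and let $M_\ast$ be separable. The following conditions are equivalent:
\begin{enumerate}[\rm(i)]
\item $M_\ast$ is isomorphic to a subspace of $N_\ast$;
\item $M_\ast$ is isometric to a contractively complemented subspace of $N_\ast$;
\item there is a central projection $z\in M$ such that $zM\oplus((1-z)M)^\op$ is $\ast$-isomorphic to an expected subalgebra of $N$.
\end{enumerate}
\end{theo}

The proof will be given after Theorem~\ref{complete}. Up to and including Proposition~\ref{step3} we assume that $M\ne0$ has separable predual and that $N$ is $\si$-finite and properly infinite. We begin with a substitute for compactness. Since it gives convergence in norm, lower estimates survive the passage to the limit.

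\begin{lem}\label{compact}
Let $X$ be a separable Banach space and let $S_j:X\to L^1(N)$, $j\in\mathbb N$, be linear maps. For a finitely supported probability vector $t$ let $R_t(x)$ be the row $(\sqrt{t_j}\,S_jx)_j$. Suppose that $\sup_t\|R_t\|<\infty$. Then there are probability vectors $t^n$ with successive finite supports, and partial isometries $w_n\in N\ot B(\ell^2)$, such that for every $x\in X$
\[
R_{t^n}(x)w_nw_n^\ast=R_{t^n}(x)\quad\text{and}\quad R_{t^n}(x)w_n\ \text{converges in norm.}
\]
The same holds for columns, with $w_n$ acting on the left.
\end{lem}

\begin{proof}
Take a sequence $(x_k)$ with dense linear span and with $\sum\|x_k\|<\infty$. View it as a column $\mathbf x$, and put $d_t=(R_t(\mathbf x)R_t(\mathbf x)^\ast)^{1/2}$. These elements of $L^1(N\ot B(\ell^2))$ are positive and uniformly bounded, and $d_t^2$ is an affine function of $t$. The numbers
\[
\mu_n=\sup\{\|d_t\|\mid\operatorname{supp}t\subset[n,\infty)\}
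\]
decrease to some $\mu$. Choose $t^n$ with successive supports so that the norms of $d_n=d_{t^n}$ tend to $\mu$.

Let $m>n$. The row $y=\frac12(d_n+d_m,\,d_n-d_m)$ satisfies $yy^\ast=\frac12(d_n^2+d_m^2)$, and so $\|y\|\le\mu_n$. The norm is additive on positive elements. Hence \eqref{row} gives
\[
\|d_n-d_m\|^2\le4\mu_n^2-(\|d_n\|+\|d_m\|)^2\to0 .
\]
Let $R_{t^n}(\mathbf x)=d_nw_n^\ast$ be the polar decomposition. Then $R_{t^n}(x_k)w_n$ is the $k$-th row of $d_n$. Both assertions therefore hold for each $x_k$, and by density for all $x$. The statement for columns follows by taking adjoints.
\end{proof}

The counterexample to the Vitali-Hahn-Saks Theorem in \cite{CH} is a single line of an array of matrix units. The next lemma describes the image of the whole array under an arbitrary operator, modulo a weakly compact set.

\begin{lem}\label{split}
Let $T:L^1(M\ot B(\ell^2))\to L^1(N)$ be bounded and put $T_{ij}(x)=T(x\otimes e_{ij})$. Let $D\subset L^1(M)$ be countable. There are an infinite set $I\subset\mathbb N$ and pairwise orthogonal projections $(p_i)_{i\in I}$ in $N$ such that, for each $x\in D$, the set
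\[
\{T_{ij}(x)-p_iT_{ij}(x)p_j-p_jT_{ij}(x)p_i\mid i,j\in I,\ i\ne j\}
\]
is weakly relatively compact.
\end{lem}

\begin{proof}
Each row and each column of the array $(T_{ij}(x))$ is the image of the basis of $\ell^2$ under an operator of norm at most $\|T\|\|x\|$. Apply (B) to the $k$-th row and the $k$-th column for each $x\in D$. Take a convex combination of the resulting states, with positive weights that do not depend on $k$. We get normal states $\alpha_k$ and constants $C_x$ such that
\begin{equation}\label{control}
|\tr(aT_{ij}(x))|\le C_x\,\alpha_k(a^\ast a+aa^\ast)^{1/2}\quad\text{for }k\in\{i,j\},\ x\in D.
\end{equation}
Choose $I$ and $(p_k)$ by (C), so that the functionals $\beta_k=\alpha_k-p_k\alpha_kp_k$, $k\in I$, form a weakly relatively compact set.

Fix $x\in D$. Let $\mathcal K$ be the set of all $qT_{ij}(x)q$, where $i\ne j$ belong to $I$ and $q$ is one of $1-p_i$, $1-p_j$, $1-p_i-p_j$. Take a sequence $y_n=q_nT_{i_nj_n}(x)q_n$ in $\mathcal K$ and a bounded $\si$-strong$^\ast$ null sequence $(a_n)$. Every subsequence of $(q_n)$ has a strongly convergent subsequence. Thus $b_n=q_na_nq_n$ is $\si$-strong$^\ast$ null, and so is $c_n=b_n^\ast b_n+b_nb_n^\ast$. There is $k_n\in\{i_n,j_n\}$ with $p_{k_n}q_n=0$. By \eqref{control} and (A),
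\[
|\tr(a_ny_n)|^2\le C_x^2\,\alpha_{k_n}(c_n)=C_x^2\,\beta_{k_n}(c_n)\to0 .
\]
So $\mathcal K$ is weakly relatively compact by (A). It remains to note that
\begin{align*}
y-p_iyp_j-p_jyp_i={}&(1-p_i)y(1-p_i)+(1-p_j)y(1-p_j)\\
&-(1-p_i-p_j)y(1-p_i-p_j).\qedhere
\end{align*}
\end{proof}

\begin{pr}\label{step1}
If $M$ is properly infinite and $L^1(M)$ is isomorphic to a subspace of $L^1(N)$, then there is a complete embedding of $L^1(M)$ into $L^1(N\oplus N^\op)$.
\end{pr}

\begin{proof}
Since $M\cong M\ot B(\ell^2)$, there is an operator $T$ as in Lemma~\ref{split} with $c\|x\|\le\|Tx\|\le\|x\|$ for some $c>0$. Apply that lemma to a dense set $D$, and relabel so that $I=\mathbb N$. Put $\widetilde N=N\oplus N^\op$ and
\[
S_{ij}(x)=p_iT_{ij}(x)p_j\oplus p_jT_{ij}(x)p_i\in L^1(\widetilde N).
\]
The products are written here in $N$. In $\widetilde N$ this element has left support under $p_i\oplus p_i$ and right support under $p_j\oplus p_j$.

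Let $x=[x_{kl}]$ be a finite matrix over $L^1(M)$. Let $\mathbf i=(i_k)$ consist of distinct odd numbers and $\mathbf j=(j_l)$ of distinct even numbers. Write $S_{\mathbf{ij}}(x)=[S_{i_kj_l}(x_{kl})]$. By the remark on supports, the norm of this matrix is the norm of the sum of its entries. If $\ep_k,\ep'_l$ are independent random signs, then
\[
\sum_{k,l}p_{i_k}T_{i_kj_l}(x_{kl})p_{j_l}=\mathbb E\Big[\Big(\sum_k\ep_kp_{i_k}\Big)T\Big(\sum_{k,l}\ep_k\ep_l'x_{kl}\otimes e_{i_kj_l}\Big)\Big(\sum_l\ep_l'p_{j_l}\Big)\Big].
\]
The second component is obtained by interchanging the outer factors. Hence
\begin{equation}\label{upper}
\|S_{\mathbf{ij}}(x)\|\le2\|x\| .
\end{equation}

We claim that, for each fixed $x$,
\begin{equation}\label{lower}
\liminf\|S_{\mathbf{ij}}(x)\|\ge c\|x\|\quad\text{as all indices in $\mathbf i$ and $\mathbf j$ tend to }\infty .
\end{equation}
By \eqref{upper} we may assume that the entries of $x$ lie in $D$. If the claim fails, there are $c'<c$ and pairwise disjoint tuples $(\mathbf i^n,\mathbf j^n)$ with $\|S_{\mathbf i^n\mathbf j^n}(x)\|\le c'\|x\|$. The elements $x^n=\sum x_{kl}\otimes e_{i^n_kj^n_l}$ have norm $\|x\|$, orthogonal left supports and orthogonal right supports. By Lemma~\ref{split}, $Tx^n=y_n+r_n$, where $\|y_n\|\le c'\|x\|$ and $\{r_n\}$ is weakly relatively compact. For all finitely supported scalar sequences $(t_n)$ we obtain
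\[
\Big\|\sum t_nr_n\Big\|\ge(c-c')\|x\|\sum|t_n| .
\]
So $(r_n)$ is equivalent to the basis of $\ell^1$. This contradicts weak compactness and proves \eqref{lower}.

It remains to remove the dependence on the indices. Let $X$ be the $\ell^1$-sum of copies of $L^1(M)$ indexed by the odd numbers. By \eqref{upper}, Lemma~\ref{compact} applies to the maps $(x_i)\mapsto\sum_iS_{ij}(x_i)$, $j$ even. It provides $t^n$ and $w_n$, independent of $i$, such that the limit
\[
R_i(x)=\lim_n\big(\sqrt{t^n_j}\,S_{ij}(x)\big)_j\,w_n
\]
exists for all odd $i$ and all $x\in L^1(M)$. We regard this row as an element of $L^1(\widetilde N)$. For a finite matrix $x$ put $R_{\mathbf i}(x)=[R_{i_k}(x_{kl})]$. Using $t^{n+l}$ in the $l$-th column, we have
\[
\|R_{\mathbf i}(x)\|=\lim_n\|Y_n\|,\qquad Y_n=\Big[\sqrt{t_j^{n+l}}\,S_{i_kj}(x_{kl})\Big]_{k,(l,j)} .
\]
The supports of the vectors $t^{n+l}$ are disjoint. So \eqref{upper} applies to the matrix $[(t^{n+l}_j)^{1/2}x_{kl}]_{k,(l,j)}$, whose norm is $\|x\|$. This gives $\|R_{\mathbf i}(x)\|\le2\|x\|$.

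On the other hand,
\[
Y_nY_n^\ast=\mathbb E\,S_{\mathbf{ij}}(x)S_{\mathbf{ij}}(x)^\ast,
\]
where the indices $j_l$ are independent with laws $t^{n+l}$. By \eqref{row}, $\|Y_n\|$ is at least the smallest of the norms $\|S_{\mathbf{ij}}(x)\|$ that occur. So \eqref{lower} gives $\liminf_{\mathbf i}\|R_{\mathbf i}(x)\|\ge c\|x\|$.

Now apply the column version of Lemma~\ref{compact} to the maps $R_i$. Let $S$ be the limit map and $s^n$ the probability vectors. Then $\|Sx\|=\lim\|Z_n\|$, where
\[
Z_n=\Big[\sqrt{s_i^{n+k}}\,R_i(x_{kl})\Big]_{(k,i),l},\qquad Z_n^\ast Z_n=\mathbb E\,R_{\mathbf i}(x)^\ast R_{\mathbf i}(x),
\]
and the $i_k$ are independent with laws $s^{n+k}$. The same two estimates give $c\|x\|\le\|Sx\|\le2\|x\|$.
\end{proof}

In the second step we first arrange that the adjoint of the embedding almost attains its norm at the unit of $M$.

\begin{lem}\label{norming}
If there is a complete embedding of $L^1(M)$ into $L^1(N)$, then there is one whose adjoint $\f$ is completely contractive and has the following property. For every $\ep\in(0,1)$ there are a contraction $a\in N\ot B(\ell^2)$ and columns $\lambda,\kappa$ over $M$ such that
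\[
\lambda^\ast\lambda=\kappa^\ast\kappa=1\quad\text{and}\quad\kappa^\ast\f(a)\lambda\ge1-\ep .
\]
\end{lem}

\begin{proof}
Let $T$ be a complete embedding, with constants $c,C$. We first modify it so that
\begin{equation}\label{central}
\|z\f(\cdot)\|_{cb}=1\quad\text{for every nonzero central projection }z\in M .
\end{equation}
For a factor it is enough to multiply $T$ by a scalar.

In general, take finite central partitions of unity $\mathcal P_j$, each refining the previous one, that generate the centre. Apply Lemma~\ref{compact} to the rows $S_j(x)=(T(zx))_{z\in\mathcal P_j}$. Each $R_t$ has the form $x\mapsto T(x\beta)$ for a row $\beta$ with $\beta\beta^\ast=1$. Hence the limit $T'$ is a complete embedding with the same constants. It satisfies $T'(zx)T'((1-z)y)^\ast=0$ when $z$ is a sum of members of some $\mathcal P_j$, and by continuity for every central projection $z$. Repeating the construction with columns preserves this relation and adds the relation $T'(zx)^\ast T'((1-z)y)=0$.

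So we may assume that, for each matrix $x$, the function $z\mapsto\|T(zx)\|$ is a measure on the central projections. Let $g_x$ be its derivative with respect to $z\mapsto\|zx\|$, taken to be zero off the central support of $x$. The central element $g=\sup_xg_x$ satisfies $c\le g\le C$, and $\|T(g^{-1}x)\|=\|g^{-1}g_xx\|$. Thus $x\mapsto T(g^{-1}x)$ is a complete embedding satisfying \eqref{central}.

Let $q\in M$ be a nonzero projection with central support $z$. By \eqref{central} there is a contraction $a\in M_d(N)$ with $\|z\f(a)\|>1-\ep$. Let $z\f(a)=ub$ be the polar decomposition and let $r$ be the spectral projection of $b$ for $(1-\ep,1]$. As $0\ne r\le z\otimes1$, there is a nonzero partially isometric column $\lambda$ with $\lambda\lambda^\ast\le r$ and $q':=\lambda^\ast\lambda\le q$. The column $\kappa=u\lambda$ satisfies $\kappa^\ast\kappa=q'$ and
\[
\kappa^\ast\f(a)\lambda=\lambda^\ast b\lambda\ge(1-\ep)q' .
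\]
A maximal orthogonal family of projections $q_i'$ obtained in this way is therefore countable and has sum $1$. Stack the corresponding columns $\lambda_i$, stack the columns $\kappa_i$, and put $a=\bigoplus a_i$.
\end{proof}

\begin{pr}\label{step2}
If there is a complete embedding of $L^1(M)$ into $L^1(N)$, then there is one of the form
\begin{equation}\label{cp}
\xi\eta^\ast\mapsto U(\xi)U(\eta)^\ast\qquad(\xi,\eta\in L^2(M)),
\end{equation}
where $U:L^2(M)\to L^2(N)$ is a linear contraction.
\end{pr}

\begin{proof}
Take $T$ and $\f$ as in Lemma~\ref{norming}, and let $c$ be the lower constant of $T$. As a left $N$-module, $L^2(N)\otimes\ell^2$ is contained in $L^2(N)$. So (D), applied to $\f:N\to M\subset B(L^2(M))$, gives contractions $V,W:L^2(M)\to L^2(N)$ with $(\f(a)\xi,\eta)=(aV\xi,W\eta)$. Equivalently,
\[
T(\xi\eta^\ast)=V(\xi)W(\eta)^\ast .
\]
Let $a_j,\lambda_j,\kappa_j$ be given by Lemma~\ref{norming} for $\ep=2^{-j}$. Define contractions of $L^2(M)$ into the columns over $L^2(N)$ by
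\[
V_j(\xi)=\begin{pmatrix}a_j\\(1-a_j^\ast a_j)^{1/2}\end{pmatrix}V(\lambda_j\xi),\qquad W_j(\xi)=\begin{pmatrix}1\\0\end{pmatrix}W(\kappa_j\xi).
\]
Since $(V_j\xi,W_j\xi)=(\kappa_j^\ast\f(a_j)\lambda_j\xi,\xi)\ge(1-2^{-j})\|\xi\|^2$, we have $\|V_j-W_j\|\to0$.

Let $k\in L^1(N)$ be the density of a faithful normal state. The column version of Lemma~\ref{compact} applies to the maps $\xi\mapsto V_j(\xi)k^{1/2}$, by H\"older's inequality. With the resulting $t^n$ and $w_n$, form the columns
\[
V^n(\xi)=\big(\sqrt{t_j^n}\,V_j(\xi)\big)_j,\qquad W^n(\xi)=\big(\sqrt{t_j^n}\,W_j(\xi)\big)_j .
\]
Then $\|V^n-W^n\|\to0$ and $w_n^\ast w_nV^n(\xi)=V^n(\xi)$. Moreover, $w_nV^n(\xi)k^{1/2}$ converges in $L^1$. The sequence $w_nV^n(\xi)$ is bounded in $L^2$, and $k^{1/2}N$ is dense in $L^2(N)$. Therefore this sequence has a weak limit $U(\xi)$, and
\begin{equation}\label{conv}
\|w_nV^n(\xi)\zeta-U(\xi)\zeta\|_1\to0\quad\text{for every }\zeta\in L^2(N).
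\end{equation}
We regard all these columns as elements of $L^2(N)$.

Let $\xi,\eta$ be finite matrices over $L^2(M)$ with the same number of columns, and put $x=\xi\eta^\ast$. Let $\lambda$ and $\kappa$ be the isometric columns $((t^n_j)^{1/2}\lambda_j)_j$ and $((t^m_j)^{1/2}\kappa_j)_j$. The matrix $V^n(\xi)W^m(\eta)^\ast$ is obtained from $[T(\lambda x_{il}\kappa^\ast)]_{i,l}$ by multiplying by an isometry on the left and by a coisometry on the right. Hence its norm lies between $c\|x\|$ and $\|x\|$, for all $n$ and $m$. Using \eqref{conv} twice,
\[
\|U(\xi)U(\eta)^\ast\|=\lim_n\lim_m\|V^n(\xi)V^m(\eta)^\ast\|=\lim_n\lim_m\|V^n(\xi)W^m(\eta)^\ast\| .
\]
Thus $c\|\xi\eta^\ast\|\le\|U(\xi)U(\eta)^\ast\|\le\|\xi\eta^\ast\|$. Applied to rows, this shows that \eqref{cp} defines a linear map. Applied to all matrices, it shows that this map is a complete embedding.
\end{proof}

The third step needs two lemmas. The first says that weighted row and column bounds can be lifted simultaneously.

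\begin{lem}\label{lift}
Let $\f:N\to M$ be the adjoint of a complete embedding. There is a constant $L$ with the following property. If finitely many $m_j\in M$ and $r_j>0$ satisfy
\[
\sum r_jm_jm_j^\ast\le1,\qquad\sum r_j^{-1}m_j^\ast m_j\le1,
\]
then there are $a_j\in N$ with $\f(a_j)=m_j$, $\sum r_ja_ja_j^\ast\le L$ and $\sum r_j^{-1}a_j^\ast a_j\le L$.
\end{lem}

\begin{proof}
Consider first a family $(x_\iota)$ in $M_d(M)$ as in (E). Lift the function $F$ pointwise to an $M_d(N)$-valued function $G$ with $\|G\|_\infty\le K/c$. Then $y_\iota=\mathbb E(\ep_\iota G)$ lifts $x_\iota$. By Bessel's inequality both $\sum y_\iota y_\iota^\ast$ and $\sum y_\iota^\ast y_\iota$ are at most $L_0=(K/c)^2$.

At the cost of an absolute factor in $L$ we may assume that $r_j=2^{k_j}$ with $k_j\in\mathbb Z$. Fix an integer $k>\max|k_j|$ and put $\Lambda=\{k,\dots,3k-1\}$. Take disjoint index sets $I_0,\dots,I_{4k-1}$ with $|I_l|=4^l$, and let $P_l=\sum_{u\in I_l}e_{uu}$. For $l\in\Lambda$, $u\in I_l$ and $v\in I_{l+k_j}$ define
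\[
x_{juv}=(|I_l||I_{l+k_j}|)^{-1/4}\,m_j\otimes e_{uv}.
\]
Then
\begin{align*}
\sum x_{juv}x_{juv}^\ast&=\sum_j\sum_{l\in\Lambda}r_jm_jm_j^\ast\otimes P_l\le1,\\
\sum x_{juv}^\ast x_{juv}&=\sum_j\sum_{l\in\Lambda}r_j^{-1}m_j^\ast m_j\otimes P_{l+k_j}\le1 .
\end{align*}
Lift this family to $(y_{juv})$ as above. Let $a_{juv}$ be the $(u,v)$ entry of $y_{juv}$ multiplied by $(|I_l||I_{l+k_j}|)^{1/4}$, so that $\f(a_{juv})=m_j$. Let $a_{jl}$ be the mean of $a_{juv}$ over $I_l\times I_{l+k_j}$.

Average the diagonal entries of $\sum y_{juv}y_{juv}^\ast$ over $I_l$, and those of $\sum y_{juv}^\ast y_{juv}$ over $I_{l'}$. Since $a\mapsto aa^\ast$ and $a\mapsto a^\ast a$ are convex, we get
\[
\sum_jr_ja_{jl}a_{jl}^\ast\le L_0\quad(l\in\Lambda),\qquad\sum_{(j,l):\,l+k_j=l'}r_j^{-1}a_{jl}^\ast a_{jl}\le L_0\quad(0\le l'<4k).
\]
Let $a_j$ be the mean of $a_{jl}$ over the $2k$ values $l\in\Lambda$. By convexity again, the two required sums are at most $L_0$ and $2L_0$.
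\end{proof}

Fix the density $h$ of a faithful normal state on $M$, and let $\si_t=h^{it}\cdot h^{-it}$ be its modular group. Let $\mathcal A$ be the algebra of those $m\in M$ for which $t\mapsto\si_t(m)$ has a bounded $\si$-weakly continuous extension to the strip $|\operatorname{Im}z|\le1/4$ that is analytic inside. Being a Poisson integral, the extension is $\si$-strong$^\ast$ continuous. For $m\in\mathcal A$ write
\[
m'=\si_{i/4}(m),\qquad m''=\si_{-i/4}(m),
\]
so that $h^{1/4}mh^{1/4}=h^{1/2}m'=m''h^{1/2}$. Call a finite family $\mathbf m=(m_j)$ in $\mathcal A$ \emph{balanced} if
\[
\sum m_j'(m_j')^\ast=\sum(m_j'')^\ast m_j''=1 .
\]
Given a normal unital $\ast$-homomorphism $\theta$ of $M$ into a von Neumann algebra $Q$, we define an operator on $L^2(Q)$ by
\[
P^\theta_{\mathbf m}\,\xi=\sum\theta(m_j)\,\xi\,\theta(m_j)^\ast .
\]
As $\mathbf m$ runs over the balanced families, these operators form a convex semigroup. They preserve the positive cone.

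\begin{lem}\label{balanced}
For every balanced $\mathbf m$ and every $\xi\in L^2(Q)^+$ we have $\|P^\theta_{\mathbf m}\xi\|\le\|\xi\|$. Moreover, there is a countable set $\mathcal F$ of balanced families, independent of $Q$ and $\theta$, with the following property. If a nonzero $\zeta\in L^2(Q)^+$ is fixed by $P^\theta_{\mathbf m}$ for all $\mathbf m\in\mathcal F$, then the support $s$ of $\zeta$ commutes with $\theta(M)$, and $s\theta(M)$ is an expected subalgebra of $Q$.
\end{lem}

\begin{proof}
Let $\psi_1,\psi_2\in L^1(Q)$ be densities of states. For $0\le\operatorname{Re}z\le1$ put $b_j(z)=\theta(\si_{i/4-iz/2}(m_j))$ and
\[
F(z)=\sum_j\tr\big(\psi_1^{1-z}\,b_j(z)\,\psi_2^{z}\,b_j(\bar z)^\ast\big),
\]
with imaginary powers taken on the supports. By the spectral theorem for the relative modular operator, $F$ is bounded and continuous on the strip, and analytic inside. For real $t$,
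\begin{align}
F(it)&=\sum_j\big(\psi_1^{1/2-it}\theta(\si_{t/2}m_j')\psi_2^{it},\ \psi_1^{1/2}\theta(\si_{-t/2}m_j')\big),\label{boundary}\\
F(1+it)&=\sum_j\big(\psi_1^{-it}\theta(\si_{t/2}m_j'')\psi_2^{1/2+it},\ \theta(\si_{-t/2}m_j'')\psi_2^{1/2}\big).\notag
\end{align}
Since $\mathbf m$ is balanced, these are inner products of vectors in the unit ball of $\ell^2(L^2(Q))$. Hence $|F|\le1$ on the strip. As $F(1/2)=(P_{\mathbf m}^\theta\psi_2^{1/2},\psi_1^{1/2})$, the first assertion follows.

Let $m=m^\ast$ be an entire element for $\si$ with $\|m'\|\le1$. We complete it to a balanced pair. The self-adjoint element $\eta=h^{1/4}mh^{1/4}$ satisfies $\eta^2=h^{1/2}m'(m')^\ast h^{1/2}\le h$. Put $\eta_0=(h-\eta^2)^{1/2}$. Since $\eta_0^2\le h$, there is $\gamma\in M$ with
\[
\eta_0=h^{1/2}\gamma=\gamma^\ast h^{1/2},\qquad\gamma\gamma^\ast=1-m'(m')^\ast .
\]
The first relation says that $\gamma$ lies in the domain of $\si_{-i/2}$ and that $\si_{-i/2}(\gamma)=\gamma^\ast$. Thus $m_0=\si_{-i/4}(\gamma)$ belongs to $\mathcal A$, with $m_0'=\gamma$ and $m_0''=\gamma^\ast$. Also $m''=(m')^\ast$. So the pair $(m,m_0)$ is balanced. Let $\mathcal F$ consist of countably many such pairs, chosen so that the elements $m'$ span a $\si$-weakly dense subspace of $M$.

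Let $\zeta$ be as in the statement, with $\|\zeta\|=1$. Take $\psi_1=\psi_2=\psi=\zeta^2$ and $\mathbf m=(m,m_0)\in\mathcal F$. Then $F(1/2)=1$, so $F$ is constant by the maximum principle. The two vectors in \eqref{boundary} must therefore coincide. Cancelling $\psi^{1/2}$, we get
\[
\psi^{-it}\theta(\si_{t/2}x)\psi^{it}=s\,\theta(\si_{-t/2}x)\qquad(t\in\mathbb R)
\]
for $x=m'$, and hence for all $x\in M$. For $t=0$ this shows that $s$ commutes with $\theta(M)$. For general $t$ it shows that $s\theta(M)$ is invariant under the modular group of $\psi$ on $sQs$. Now (F) applies.
\end{proof}

\begin{pr}\label{step3}
If there is a complete embedding of $L^1(M)$ into $L^1(N)$, then $zM$ is $\ast$-isomorphic to an expected subalgebra of $N$ for some nonzero central projection $z\in M$.
\end{pr}

\begin{proof}
By Proposition~\ref{step2} we may take an embedding $T$ of the form \eqref{cp}. Let $\f$ be its adjoint. The closed left $N$-module generated by the range of $U$ is $L^2(N)e$ for a projection $e\in N$. For $m\in M$ and $a,b\in N$ we have
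\[
(aU(\xi m),bU(\eta))=\tr\big(b^\ast a\,T(\xi m\eta^\ast)\big)=(aU(\xi),bU(\eta m^\ast)).
\]
Consequently $\sum a_iU(\xi_i)\mapsto\sum a_iU(\xi_im)$ defines a unitary operator on $L^2(N)e$ if $m$ is unitary, and so a bounded operator for every $m$. This operator commutes with the left action of $N$ and depends normally on $m$. Hence there is a normal unital $\ast$-homomorphism $\pi$ of $M$ into $Q=eNe$ with
\[
U(\xi m)=U(\xi)\pi(m).
\]

Let $U(h^{1/2})=v\omega^{1/2}$ be the polar decomposition. Then $\omega\in L^1(Q)^+$, $\tr\omega\le1$, and
\[
T(h^{1/2}mh^{1/2})=v\,\omega^{1/2}\pi(m)\,\omega^{1/2}v^\ast .
\]
Put $|m|_h=\|h^{1/4}mh^{1/4}\|_2$ for $m\in M$, and $|b|_\omega=\|\omega^{1/4}b\,\omega^{1/4}\|_2$ for $b\in Q$. Let $m_j,r_j,a_j$ be as in Lemma~\ref{lift} and put $b_j=v^\ast a_jv$. By the Cauchy-Schwarz inequality,
\[
\sum|b_j|_\omega^2\le\sum\|\omega^{1/2}b_j\|_2\|b_j\omega^{1/2}\|_2\le\Big\|\sum r_jb_jb_j^\ast\Big\|^{1/2}\Big\|\sum r_j^{-1}b_j^\ast b_j\Big\|^{1/2}\le L .
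\]
Furthermore,
\[
|m_j|_h^2=\tr\big(\f(a_j)h^{1/2}m_j^\ast h^{1/2}\big)=\tr\big(b_j\omega^{1/2}\pi(m_j)^\ast\omega^{1/2}\big)\le|b_j|_\omega|\pi(m_j)|_\omega .
\]
Thus every family satisfying the hypothesis of Lemma~\ref{lift} obeys
\begin{equation}\label{key}
\Big(\sum|m_j|_h^2\Big)^2\le L\sum|\pi(m_j)|_\omega^2 .
\end{equation}

Now let $\mathbf m=(m_j)$ be balanced, so that $\sum|m_j|_h^2=\sum\|h^{1/2}m_j'\|_2^2=1$. To apply \eqref{key} we decompose $\mathbf m$ into modular frequencies. Let $f$ be the positive multiple of $e^{-z^2}$ for which $\int|f(t\pm i/4)|^2dt=1$. Put $\delta=\int f(t)^2dt$ and
\[
m_{j,s}=\frac1{\sqrt{2\pi}}\int f(t)e^{-ist}\si_t(m_j)\,dt\qquad(s\in\mathbb R).
\]
Shifting the contour by $\pm i/4$ gives
\begin{align*}
e^{-s/4}m_{j,s}&=\frac1{\sqrt{2\pi}}\int f(t+i/4)e^{-ist}\si_t(m_j')\,dt,\\
e^{s/4}m_{j,s}&=\frac1{\sqrt{2\pi}}\int f(t-i/4)e^{-ist}\si_t(m_j'')\,dt .
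\end{align*}
By Plancherel's Theorem for functions with values in a Hilbert space,
\begin{gather*}
\sum_j\int e^{-s/2}m_{j,s}m_{j,s}^\ast\,ds=\sum_j\int e^{s/2}m_{j,s}^\ast m_{j,s}\,ds=1,\\
\sum_j\int|m_{j,s}|_h^2\,ds=\delta,\qquad\int|\pi(m_{j,s})|_\omega^2\,ds=\int f(t)^2|\pi\si_t(m_j)|_\omega^2\,dt .
\end{gather*}
The maps $s\mapsto m_{j,s}$ are norm continuous. Apply \eqref{key} to Riemann sums over bounded intervals, with weights $r=e^{-s/2}$, and pass to the limit. We obtain
\begin{equation}\label{uniform}
\int f(t)^2\sum_j|\pi\si_t(m_j)|_\omega^2\,dt\ge\delta^2/L\quad\text{for every balanced }\mathbf m .
\end{equation}

Define $\theta:M\to L^\infty(\mathbb R)\ot Q$ by $\theta(m)(t)=\pi\si_t(m)$. Let $\xi_0=f\otimes\omega^{1/2}$, a positive vector in $L^2(\mathbb R;L^2(Q))$. The left side of \eqref{uniform} equals $(P^\theta_{\mathbf m}\xi_0,\xi_0)$. Therefore the closure $\mathcal C$ of the convex set $\{P^\theta_{\mathbf m}\xi_0\mid\mathbf m\text{ balanced}\}$ does not contain zero. It consists of positive vectors. By Lemma~\ref{balanced}, each $P_{\mathbf m}^\theta$ maps $\mathcal C$ into itself without increasing norms. So the unique element $\zeta$ of least norm in $\mathcal C$ is a nonzero common fixed point.

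Since $\mathcal F$ is countable, there is $t\in\mathbb R$ such that $\zeta(t)$ is positive, nonzero, and fixed by $P_{\mathbf m}^{\pi\si_t}$ for all $\mathbf m\in\mathcal F$. Let $s$ be its support. By Lemma~\ref{balanced}, the map $m\mapsto s\,\pi\si_t(m)$ is a nonzero normal $\ast$-homomorphism onto an expected subalgebra of $N$. Its kernel is $(1-z)M$ for a nonzero central projection $z$.
\end{proof}

We now drop the assumption that $N$ is $\si$-finite. The next theorem removes injectivity and complementation from the result of Haagerup and Musat. Here $M$ may be of any type.

\begin{theo}\label{complete}
Let $M_\ast$ be separable and let $N$ be properly infinite. There is a complete embedding of $M_\ast$ into $N_\ast$ if, and only if, $M$ is $\ast$-isomorphic to an expected subalgebra of $N$.
\end{theo}

\begin{proof}
Let $E:eNe\to M$ be a normal conditional expectation. The preadjoint of $a\mapsto E(eae)$ is a complete contraction, and restriction to $M$ is a completely contractive left inverse for it. So it is a complete isometry onto a contractively complemented subspace.

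Conversely, a separable subspace of $L^1(N)$ lies in $eL^1(N)e$ for a $\si$-finite projection $e$, and $eNe\ot B(\ell^2)$ is isomorphic to a corner of $N$. Thus we may assume that $N$ is $\si$-finite. A complete embedding restricts to a complete embedding on the predual of each direct summand of $M$. By Proposition~\ref{step3} and Zorn's Lemma there is a countable central partition of unity $(z_n)$ such that each $z_nM$ is isomorphic to an expected subalgebra $P_n$ of $N$. Then $\bigoplus s_nP_ns_n^\ast$ is an expected subalgebra isomorphic to $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An algebra and its opposite have isometric preduals. So (iii)$\Rightarrow$(ii) follows from the first paragraph of the last proof. The implication (ii)$\Rightarrow$(i) is trivial.

Assume (i). As above, we may take $N$ to be $\si$-finite. By Proposition~\ref{step1} and Theorem~\ref{complete}, we can identify $M$ with the range of a faithful normal conditional expectation $E$ on $e_1Ne_1\oplus e_2N^\op e_2$, for some projections $e_1,e_2$. The elements $E(e_1)$ and $E(e_2)$ are central in $M$ and have sum $1$. Let $z$ be the spectral projection of $E(e_1)$ for $[1/2,1]$. Then $x\mapsto xe_1$ is injective on $zM$. With the inverse taken in $zM$, the map
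\[
y\mapsto(zE(e_1))^{-1}E(y)\,e_1
\]
is a faithful normal conditional expectation of $ze_1Nze_1$ onto $zMe_1$. So $zM$ is isomorphic to an expected subalgebra of $N$. In the same way $(1-z)M$ is isomorphic to an expected subalgebra of $N^\op$, and its opposite to one of $N$. Moving the two subalgebras into orthogonal corners gives (iii).
\end{proof}

\begin{theo}\label{class}
Let $M$ and $N$ be properly infinite von Neumann algebras with separable preduals. The following conditions are equivalent:
\begin{enumerate}[\rm(i)]
\item $M_\ast$ and $N_\ast$ are isomorphic Banach spaces;
\item each of $M_\ast$, $N_\ast$ is isomorphic to a subspace of the other;
\item each of $M$, $N$ is Jordan $\ast$-isomorphic to an expected subalgebra of the other.
\end{enumerate}
\end{theo}

\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii) by Theorem~\ref{main}. Assume (iii). Jordan $\ast$-isomorphisms are normal isometries, so each of $X=M_\ast$, $Y=N_\ast$ is isomorphic to a complemented subspace of the other. We finish by Pe\l czy\'nski's method, as in \cite{HRS}. Since $M\cong M\ot B(\ell^2)$, we have $X\cong\ell^1(X)\oplus X_0$ for some $X_0$. Hence $X\cong\ell^1(X)\oplus X\cong\ell^1(X)$, and in particular $X\cong X\oplus X$. Writing $Y\cong X\oplus Y_0$, we get $Y\cong X\oplus Y$. By symmetry $X\cong X\oplus Y$.
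\end{proof}

By Theorem~\ref{main}, any property that passes to expected subalgebras, opposites and finite direct sums also passes along Banach space embeddings of properly infinite separable preduals. For semifiniteness this recovers the theorem of Huang and Sukochev \cite{HS} on preduals, in the separable case. We close with consequences that concern non-injective algebras.

\begin{cor}
Let $M$ be properly infinite with separable predual. If $M_\ast$ is isomorphic to a subspace of the predual of an injective von Neumann algebra, then $M$ is injective. Consequently, a separable $C^\ast$-algebra $A$ without tracial states is nuclear whenever it is a quotient, as a Banach space, of a nuclear $C^\ast$-algebra $B$.
\end{cor}

\begin{proof}
For the first assertion, tensor the injective algebra with $B(\ell^2)$ and apply Theorem~\ref{main}. For the second, let $\rho$ be a cyclic representation of $A$. Then $\rho(A)''$ is properly infinite. Its predual is separable and is contained in $A^\ast$, which embeds into the predual $B^\ast$ of the injective algebra $B^{\ast\ast}$. So each $\rho(A)''$ is injective. Hence $A^{\ast\ast}$ is injective, that is, $A$ is nuclear.
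\end{proof}

A von Neumann algebra is \emph{solid} if every diffuse unital expected subalgebra has injective relative commutant. Free Araki-Woods factors are solid and not injective \cite{HR}.

\begin{cor}
Let $N$ be a solid non-injective factor of type III with separable predual. Then $L^1([0,1];N_\ast)$ is not isomorphic to a subspace of $N_\ast$.
\end{cor}

\begin{proof}
This space is the predual of $L^\infty[0,1]\ot N$, and every nonzero corner of $N$ is isomorphic to $N$. If there were an embedding, Theorem~\ref{main} would give a non-injective unital expected subalgebra $P\subset N$ with diffuse centre $Z$. Then $Z$ is expected in $N$ and $P$ is expected in $Z'\cap N$. So $Z'\cap N$ is not injective, a contradiction.
\end{proof}

\begin{cor}
There is an uncountable family of factors of type III$_1$ with separable preduals such that any separable predual of a von Neumann algebra contains isomorphic copies of the preduals of only countably many members. In particular, the separable preduals of type III$_1$ factors fall into uncountably many isomorphism classes.
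\end{cor}

\begin{proof}
We use the separability argument of Ozawa \cite{Oz}. By a theorem of Gromov and Olshanskii (see \cite[Theorem 1]{Oz}), some countable group $\Gamma$ with property (T) has uncountably many pairwise non-isomorphic infinite simple ICC quotients $G_\alpha$. Put $M_\alpha=L(G_\alpha)\ot R_\infty$, where $R_\infty$ is the injective factor of type III$_1$.

Suppose that $N_\ast$ is separable and contains a copy of $(M_\alpha)_\ast$ for uncountably many $\alpha$. We may assume that $N$ is properly infinite. Since $L(G_\alpha)\cong L(G_\alpha)^\op$, Theorem~\ref{main} realizes each of these $L(G_\alpha)$ as an expected subalgebra of $N$, with unit $e_\alpha$. Let $\pi_\alpha$ be the resulting unitary representation of $\Gamma$ in $N$, taken to be trivial on $1-e_\alpha$. The trace composed with the expectation gives a unit vector $\xi_\alpha\in e_\alpha L^2(N)e_\alpha$ commuting with $\pi_\alpha(\Gamma)$.

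By separability there are $\alpha\ne\beta$ for which $\xi_\alpha\pi_\alpha(g)$ and $\xi_\beta\pi_\beta(g)$ are as close as we wish, for all $g$ in a finite Kazhdan set containing the identity. Then $\xi_\alpha$ is almost invariant under $\xi\mapsto\pi_\alpha(g)\xi\pi_\beta(g)^\ast$. So there is an invariant vector $\xi$ with $\|\xi-\xi_\alpha\|<1$. The kernel of $\Gamma\to G_\beta$ maps onto $G_\alpha$. Hence the nonzero vector $e_\alpha\xi$ is fixed by the infinite group $G_\alpha$ in a normal representation of $L(G_\alpha)$, which is impossible.
\end{proof}

\end{document}
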